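\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm,algpseudocode}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{observation}{Observation}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\opt}{\mathrm{OPT}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\Rprec}{R\,|\,\mathrm{prec}\,|\,C_{\max}}

\title{Polylogarithmic Approximation for\\ Precedence-Constrained Scheduling on Unrelated Machines}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We study makespan minimization on unrelated machines with precedence constraints, $\Rprec$. There are $n$ partially ordered jobs, and the processing time of a job depends arbitrarily on the machine that runs it. Polylogarithmic approximations are known when the precedence graph is a forest, but for general orders the known ratios are polynomial. Davies et al.\ (SODA 2022) conjectured that an $n^{\epsilon}$-approximation is NP-hard, even if every job has unit length and can run on only one machine.

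We give a randomized polynomial-time $O(\log^4 n/\log\log n)$-approximation for arbitrary orders and arbitrary processing times. For unit-length jobs the ratio is $O(\log^3 n)$, so the conjecture is false unless $\mathrm{NP}=\mathrm{ZPP}$. The same ratios hold for total weighted completion time with release dates. Our starting point is the method of Li, Xu and Zhang for robust $s$-$t$ path, which imposes every budget at every node of a hierarchy of logarithmic height and analyzes the rounding by an exponential moment. A partial order comes with no such hierarchy, so we let the linear program choose one through a metric on the jobs.
\end{abstract}

\section{Introduction}
\label{sec:intro}

Many computations are described by a directed acyclic graph of tasks, and are run on hardware where the time taken by a task depends on the device that executes it. Production processes with specialized stations have the same form. The classical model for these settings is precedence-constrained scheduling on unrelated machines, denoted by $\Rprec$.

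Each of the two features of this model can be handled on its own. Graham's list scheduling~\cite{Gra66} is a $2$-approximation for precedence constraints on identical machines. Lenstra, Shmoys and Tardos~\cite{LST90} gave a $2$-approximation for independent jobs on unrelated machines. When both features are present, polylogarithmic ratios are known only for special orders. Shmoys, Stein and Wein~\cite{SSW94} obtained one for job shops, where the order is a union of chains and each job has a prescribed machine. Kumar, Marathe, Parthasarathy and Srinivasan~\cite{KMPS09} obtained one for unrelated machines when the precedence graph is a forest, and left general orders open. To the best of our knowledge, all previous ratios for general orders are polynomial in the number $n$ of jobs or the number $m$ of machines. For example, running the jobs one at a time, each on its fastest machine, gives the ratio $\min\{n,m\}$.

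The difficulty persists when there is no assignment to choose. Davies, Kulkarni, Rothvoss, Sandeep, Tarnawski and Zhang~\cite{DKRSTZ22} called this case \emph{Unique Machine Precedence constraints Scheduling} (UMPS). As they observe, the job shop lower bound of Mastrolilli and Svensson~\cite{MS11} excludes a $\log^{1-\epsilon}n$-approximation for UMPS unless NP has randomized quasi-polynomial time algorithms. They conjectured a much stronger bound: for some constant $\epsilon>0$, it is NP-hard to approximate UMPS within $n^{\epsilon}$, even with unit-length jobs. They showed that this conjecture implies new hardness results for related machines and for communication delays.

\subsection{Our Contributions}

We show that the approximability of $\Rprec$ is polylogarithmic. We first define the problem and then state the results.

\paragraph{The Scheduling Problem.}
We are given a set $J$ of $n$ jobs with a strict partial order $\prec$, and $m$ machines. Job $j$ takes time $p_{ij}\in\mathbb{Z}_{\ge1}\cup\{\infty\}$ on machine $i$, and this time is finite for at least one $i$. A schedule assigns each job $j$ to a machine $i$ and to an uninterrupted interval of length $p_{ij}$. Intervals on the same machine must not overlap. If $j\prec k$, then $k$ cannot start before $j$ completes. The goal is to minimize the makespan, which is the largest completion time.

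Let $\Delta$ be the ratio between the largest and the smallest finite processing time. We write $\log$ for the binary logarithm, assume $n\ge4$, and put
\[
\alpha:=\log^3 n\cdot\left(1+\frac{\log\min\{n,\Delta\}}{\log\log n}\right)=O\left(\frac{\log^4n}{\log\log n}\right).
\]

\paragraph{Main Result 1 (Theorem~\ref{thm:makespan}).}
There is a randomized algorithm for $\Rprec$ that runs in expected polynomial time and always returns an $O(\alpha)$-approximate schedule.

\medskip

The approach comes from the work of Li, Xu and Zhang~\cite{LXZ24} on finding an $s$-$t$ path that is cheap in each of $k$ scenarios. The natural linear program (LP) for that problem has integrality gap $\Omega(\sqrt n)$. They overcome the gap by arranging the decisions in a tree of height $H=O(\log n)$ and imposing the budget of every scenario at every node, rather than only at the root. After rounding, the cost of a scenario, in units of its budget, has a bounded exponential moment at rate $\Theta(1/H)$. A union bound then loses a factor $O(H\log k)$.

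We regard each pair of a machine and a time window as a scenario. The natural LP again has gap $\Omega(\sqrt n)$, and it too imposes the budgets only at the root, that is, on the whole time horizon. However, the tree in~\cite{LXZ24} comes from recursively splitting a path, and we have no such decomposition of a partial order. We make three changes.
\begin{itemize}
\item The LP chooses the hierarchy. It contains a metric $\rho$ on the jobs, which says how far apart in time two jobs complete. Every machine has a budget around every job and at every radius.
\item The LP requires $\rho(j,k)\le C_k-C_j$ whenever $j\prec k$, where $C$ is the vector of fractional completion times. Hence a perturbation that is Lipschitz with respect to $\rho$ can be added to a multiple of $C$ without violating the order. This lets us give a random delay to every node of the hierarchy.
\item A fractional job is spread over many machines, and its distance to another job may depend on the machine. As a result, the local budgets can only be used on average. We show that this suffices if the moment recursion is run along a suitable order of the jobs.
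\end{itemize}

Several other ingredients are borrowed. Our LP is a spreading-metric relaxation in the sense of~\cite{ENRS00,BKRV00}. The use of a Gaussian Lipschitz function, with collisions counted by a sum over trees, follows Feige's work on bandwidth~\cite{Fei00}. Our particular function is a variant of the multi-scale embeddings of~\cite{Rao99,KLMN05}, and its analysis uses a telescoping sum over scales as in~\cite{FRT04}. Random delays go back to Leighton, Maggs and Rao~\cite{LMR94}, and the filtering of machines to Lin and Vitter~\cite{LV92}. Our last step is a form of the flattening procedure for job shops~\cite{SSW94,GPSS01}.

\paragraph{Main Result 2 (Corollary~\ref{cor:umps}).}
If all finite processing times are equal, the ratio is $O(\log^3n)$. In particular, the UMPS conjecture of~\cite{DKRSTZ22} is false unless $\mathrm{NP}=\mathrm{ZPP}$.

\medskip

This does not affect the logarithmic hardness for communication delays proved in~\cite{DKRSTZ22}, which does not use the conjecture.

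\paragraph{Main Result 3 (Theorem~\ref{thm:completion}).}
There is an $O(\alpha)$-approximation for total weighted completion time on unrelated machines with arbitrary precedence constraints and release dates.

\medskip

In fact, every job completes within a factor $O(\alpha)$ of its fractional completion time. Previously, a polylogarithmic ratio for this objective was known for forests~\cite{KMPS09}.

\subsection{Other Related Works}

\paragraph{Scheduling with Precedence Constraints.}
For related machines, Chudak and Shmoys~\cite{CS99} gave an $O(\log m)$-approximation, which Li~\cite{Li20} improved to $O(\log m/\log\log m)$. Goldberg, Paterson, Srinivasan and Sweedyk~\cite{GPSS01} improved the ratio of~\cite{SSW94} for job shops. We do not improve the known ratios for these special cases or for forests. Davies et al.~\cite{DKRTZ20} also extract a metric on the jobs from an LP, in order to handle communication delays. Their metric records whether two jobs share a machine, while ours records their distance in time.

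\paragraph{Rounding with Local Budgets.}
The rounding and the moment bound in~\cite{LXZ24} build on work on directed Steiner trees and degree-bounded network design~\cite{GLL19,DKL23}. Bamas, Li and Rohwedder~\cite{BLR25} developed this approach into a general method for adding packing constraints to dynamic programs. These algorithms start from a recursive description of the feasible solutions, and in general they take quasi-polynomial time to reach a polylogarithmic ratio. Our LP has polynomial size.

\subsection{Roadmap}

Section~\ref{sec:gap} recalls why the natural LP is too weak. Section~\ref{sec:makespan} presents the stronger LP and its rounding, and proves the first two results. Section~\ref{sec:completion} treats weighted completion time. The proofs use only elementary facts about Gaussian vectors.

\section{The Integrality Gap of Load-LP}
\label{sec:gap}

The algorithms for job shops and forests compare their output with two lower bounds: the load of a machine and the length of a chain. Let $x_{ij}$ be the fraction of job $j$ assigned to machine $i$. Throughout the paper, variables and sums involve only pairs with $p_{ij}<\infty$, and
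\[
P_j:=\sum_i p_{ij}x_{ij}
\]
is the fractional processing time of $j$. The two bounds give the following program.
\begin{align*}
\min\quad & T \tag{Load-LP}\label{load-lp}\\
\text{s.t.}\quad & \textstyle\sum_i x_{ij}=1,\qquad P_j\le C_j\le T, && \forall j\in J\\
& C_k-C_j\ge P_k, && \forall j\prec k\\
& \textstyle\sum_j p_{ij}x_{ij}\le T, && \forall i\in[m]\\
& x\ge0.
\end{align*}

A folklore example shows that the gap is at least $\sqrt n$. Take $q$ layers, each with $q$ unit jobs. The jobs of layer $i$ can run only on machine $i$, and they precede all jobs of later layers. No two jobs can run at the same time, so the optimum is $q^2=n$. But \eqref{load-lp} is feasible with $T=q$, by setting $C_j=i$ for the jobs of layer $i$.

This solution puts the entire load of a machine into one time unit. The program does not detect this, because it checks the load only against the whole horizon.

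\section{Makespan Minimization}
\label{sec:makespan}

This section proves the following theorem.

\begin{theorem}
\label{thm:makespan}
There is a randomized algorithm that, given an instance of $\Rprec$, runs in expected polynomial time and returns a feasible schedule of makespan $O(\alpha)\cdot\opt$.
\end{theorem}

We give the LP in Section~\ref{sec:lp}, and build a hierarchy from its solution in Section~\ref{sec:hierarchy}. The algorithm is in Section~\ref{sec:alg} and its analysis is in Section~\ref{sec:analysis}. All arguments remain valid if $n\ge4$ and $\Delta$ are only upper bounds on the corresponding quantities.

\subsection{LP Formulation}
\label{sec:lp}

We describe a time window by a job $z$, called its \emph{anchor}, and a radius $R$. The variable $\rho(j,z)$ stands for $|C_j-C_z|$. The variable $d_{ijz}$ stands for $x_{ij}\,|C_j-C_z|$, so it splits this distance according to the machine of $j$. We include release dates $r_j\ge0$ for later use; in this section they are zero. We write $a^+$ for $\max\{a,0\}$. The program, which we call Anchor-LP, has nonnegative variables $x,C,\rho,d$ and the following constraints.
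\begin{align}
\sum_{j:\,p_{ij}\le R}p_{ij}\left(x_{ij}-\frac{d_{ijz}}{R}\right)^{+}&\le 3R, && \forall i\in[m],\ z\in J,\ R\in\{1,2,4,\dots\} \label{lp:budget}\\
\textstyle\sum_i x_{ij}&=1, && \forall j\in J \label{lp:assign}\\
\textstyle\sum_i d_{ijz}&=\rho(j,z), && \forall j,z\in J \label{lp:split}\\
C_j&\ge r_j+P_j, && \forall j\in J \label{lp:release}\\
C_k-C_j&\ge\max\{P_k,\ \rho(j,k)\}, && \forall j\prec k \label{lp:prec}\\
\rho(j,k)&\le C_j+C_k, && \forall j,k\in J \label{lp:diam}\\
\rho(j,j)=0,\quad \rho(j,k)=\rho(k,j)&\le\rho(j,z)+\rho(z,k), && \forall j,k,z\in J. \label{lp:metric}
\end{align}

The \emph{local budgets} \eqref{lp:budget} are the counterpart of the subtree constraints of~\cite{LXZ24}. Each positive part can be linearized with one auxiliary variable. The constraint holds automatically once $R$ exceeds the sum of all finite processing times. Hence Anchor-LP has polynomial size.

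\begin{observation}
\label{obs:relax}
Every feasible schedule gives a feasible solution of Anchor-LP in which $C_j$ is the completion time of job $j$.
\end{observation}

\begin{proof}
Let $x$ be the indicator vector of the assignment, and set $\rho(j,z)=|C_j-C_z|$ and $d_{ijz}=x_{ij}\rho(j,z)$. Constraints \eqref{lp:assign}--\eqref{lp:metric} are immediate. The term of job $j$ in \eqref{lp:budget} is at most $p_{ij}$. It is positive only if $j$ runs on machine $i$ and $|C_j-C_z|<R$. Since $p_{ij}\le R$, such a job runs inside $[C_z-2R,C_z+R]$. These jobs therefore have total length at most $3R$.
\end{proof}

The local budgets exclude the bad solution of Section~\ref{sec:gap}. Let $q>6$, and let $R$ be the largest power of two below $q/6$. Let $z$ maximize $C_z$ in layer $i-1$. If every job $j$ of layer $i$ had $C_j-C_z\le R/2$, then \eqref{lp:split} and \eqref{lp:prec} would give $d_{ijz}\le R/2$. Then \eqref{lp:budget} would give $q/2\le3R$, a contradiction. So the largest completion time grows by $\Omega(q)$ in each layer.

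\subsection{Hierarchy Construction}
\label{sec:hierarchy}

Fix a feasible solution $(x,C,\rho,d)$ of Anchor-LP and a number $T\ge\max_jC_j$. By \eqref{lp:release} and \eqref{lp:diam}, we have $1\le P_j\le T$ and $\rho(j,k)\le 2T$ for all $j,k$.

Let $B\ge2$ be the largest power of two that is at most $\log n$. The set of \emph{scales} is
\[
\cS:=\{2^s: s\in\mathbb{Z},\ T/n\le 2^s\le 8BT\}.
\]
Its size is $H:=|\cS|\le\log(8Bn)+1\le4\log n$. The largest scale exceeds $4BT\ge8T$.

\paragraph{Construction Intuition.}
The hierarchy has one level for each scale $\sigma$. We would like to partition the jobs into clusters of radius about $\sigma$, and delay each cluster by an independent amount of order $\sigma$. The local budgets would limit the load that one such delay can move. But a sharp cluster boundary could separate two close jobs $j\prec k$ and reverse their order. We therefore use overlapping clusters, and let the effect of a cluster on a job fade gradually to zero. The levels need not be nested.

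\begin{definition}[Anchor Distributions and Nodes]
For $\sigma>0$ and $j,z\in J$, let
\[
Z_j(\sigma):=\sum_{u\in J}e^{-\rho(j,u)/\sigma},\qquad \pi_j^\sigma(z):=\frac{e^{-\rho(j,z)/\sigma}}{Z_j(\sigma)}.
\]
A \emph{node} is a triple $(\sigma,z,y)\in\Omega:=\cS\times J\times(0,1)$. Its \emph{level} is $\sigma$, and it \emph{contains} the jobs $j$ with $\pi_j^\sigma(z)>y$. We equip $\Omega$ with the product of the two counting measures and Lebesgue measure.
\end{definition}

At each level, the nodes that contain a given job have measure $1$. The nodes of level $\sigma$ that contain both $j$ and $k$ have measure
\[
o_\sigma(j,k):=\sum_{z\in J}\min\{\pi_j^\sigma(z),\pi_k^\sigma(z)\}.
\]
For $\ell\in\cS$, we measure the dependence between two jobs at resolution $\ell$ by
\[
\kappa_\ell(j,k):=\sum_{\sigma\in\cS:\ \sigma\ge\ell}\frac{o_\sigma(j,k)}{\sigma}.
\]

\begin{lemma}
\label{lem:anchor}
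For all jobs $j,k$:
\begin{enumerate}
\item[(i)] $|\ln\pi_j^\sigma(z)-\ln\pi_k^\sigma(z)|\le2\rho(j,k)/\sigma$ for all $\sigma\in\cS$ and $z\in J$;
\item[(ii)] $\sum_{\sigma\in\cS}\sum_{z\in J}\pi_j^\sigma(z)\,\rho(j,z)/\sigma\le2\ln n$.
\end{enumerate}
\end{lemma}

\begin{proof}
By the triangle inequality, $e^{-\rho(j,z)/\sigma}$ and $e^{-\rho(k,z)/\sigma}$ differ by a factor of at most $e^{\rho(j,k)/\sigma}$. The same then holds for $Z_j(\sigma)$ and $Z_k(\sigma)$, which gives (i).

For (ii), Jensen's inequality gives
\[
\ln\frac{Z_j(2\sigma)}{Z_j(\sigma)}=\ln\sum_{z}\pi_j^\sigma(z)\,e^{\rho(j,z)/(2\sigma)}\ge\frac12\sum_z\pi_j^\sigma(z)\frac{\rho(j,z)}{\sigma}.
\]
The left side telescopes over $\sigma\in\cS$. Its sum is at most $\ln n$, because $1\le Z_j(\sigma)\le n$ for every $\sigma>0$.
\end{proof}

Part (ii) says that a job is close to its anchors on average over the levels. This may fail once we condition on the machine of the job, so we discard the machines on which it fails.

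\begin{definition}[Admissible Machine]
For $x_{ij}>0$, let
\[
b_{ij}:=\frac1{x_{ij}}\sum_{\sigma\in\cS}\sum_{z\in J}\pi_j^\sigma(z)\frac{d_{ijz}}{\sigma}.
\]
Machine $i$ is \emph{admissible} for $j$ if $x_{ij}>0$, $p_{ij}\le4P_j$ and $b_{ij}\le8\log n$.
\end{definition}

\begin{observation}
\label{obs:filter}
For each job $j$, the sum of $x_{ij}$ over its admissible machines is at least $1/2$.
\end{observation}

\begin{proof}
Draw $i$ with probability $x_{ij}$. Then $\E[p_{ij}]=P_j$. Also $\E[b_{ij}]\le2\ln n\le 2\log n$, by \eqref{lp:split} and Lemma~\ref{lem:anchor}(ii). By Markov's inequality, each of the two thresholds is exceeded with probability at most $1/4$.
\end{proof}

We now define the delays. Informally, every node draws an independent Gaussian delay, and each job takes a weighted sum over the nodes that contain it.

\begin{definition}[Random Shift]
For each job $j$, define $\psi_j\in L^2(\Omega)$ by
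\[
\psi_j(\sigma,z,y):=\sigma\cdot\left(\ln\frac{\pi_j^\sigma(z)}{y}\right)^{+}.
\]
The \emph{random shift} is the centered Gaussian vector $h\in\mathbb{R}^J$ with $\E[h_jh_k]=\langle\psi_j,\psi_k\rangle$.
\end{definition}

Since $\int_0^a\ln(a/y)\ln(b/y)\,dy=a(2+\ln(b/a))$ for $0<a\le b$, the covariance matrix is explicit:
\begin{equation}
\label{eq:cov}
\E[h_jh_k]=\sum_{\sigma\in\cS}\sigma^2\sum_{z\in J}\min\{\pi_j^\sigma(z),\pi_k^\sigma(z)\}\left(2+\left|\ln\frac{\pi_j^\sigma(z)}{\pi_k^\sigma(z)}\right|\right).
\end{equation}

The next lemma gives the two properties that we need. Close jobs receive similar shifts. Moreover, the shift of a job remains uncertain after we reveal the shifts of jobs that share few nodes with it.

\begin{lemma}
\label{lem:shift}
The random shift has the following properties.
\begin{enumerate}
\item[(i)] $\Var(h_j-h_k)\le8H\rho(j,k)^2$ for all $j,k\in J$.
\item[(ii)] Let $\ell\in\cS$, $k\in J$ and $\emptyset\ne A\subseteq J\setminus\{k\}$. Let $I$ be an interval of length $2\ell$ that is determined by $(h_u)_{u\in A}$. Then
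\[
\Pr\left[h_k\in I\ \middle|\ (h_u)_{u\in A}\right]\le32\,\ell\sum_{u\in A}\kappa_\ell(u,k).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:anchor}(i), we have $|\psi_j-\psi_k|\le2\rho(j,k)$ at every node. The difference vanishes outside the nodes that contain $j$ or $k$, and these have measure at most $2H$. So $\Var(h_j-h_k)=\|\psi_j-\psi_k\|^2\le8H\rho(j,k)^2$, which is (i).

For (ii), let $\sigma^*$ be the smallest scale with $\sigma^*\ge\ell$ and $\sum_{u\in A}o_{\sigma^*}(u,k)\ge1/2$. Such a scale exists. Indeed, the largest scale $\sigma$ is at least $8T$ and $\rho\le 2T$, so Lemma~\ref{lem:anchor}(i) gives $o_\sigma(u,k)\ge e^{-1/2}>1/2$ for every $u$. By the choice of $\sigma^*$,
\begin{equation}
\label{eq:rhs}
32\,\ell\sum_{u\in A}\kappa_\ell(u,k)\ge\frac{16\,\ell}{\sigma^*}.
\end{equation}
If $\sigma^*=\ell$, there is nothing more to prove.

Otherwise $\sigma:=\sigma^*/2$ is a scale with $\sum_{u\in A}o_\sigma(u,k)<1/2$. Consider the nodes $(\sigma,z,y)$ of this level with $y\le e^{-1/4}\pi_k^\sigma(z)$. They have measure $e^{-1/4}>3/4$, they contain $k$, and $\psi_k\ge\sigma/4$ on them. Those that also contain a job of $A$ have measure less than $1/2$. Hence there is a set of measure at least $1/4$ on which $\psi_k\ge\sigma/4$ and every $\psi_u$ with $u\in A$ vanishes. The distance from $\psi_k$ to the span of $\{\psi_u:u\in A\}$ is therefore at least $\sigma/8=\sigma^*/16$.

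Conditioned on $(h_u)_{u\in A}$, the variable $h_k$ is Gaussian, and its standard deviation equals this distance. So it lies in $I$ with probability at most
\[
\frac{2\ell}{\sqrt{2\pi}\,\sigma^*/16}\le\frac{16\,\ell}{\sigma^*}.
\]
Together with \eqref{eq:rhs}, this proves (ii).
\end{proof}

\subsection{Algorithm}
\label{sec:alg}

Let $L:=16\log n$. Algorithm~\ref{alg:round} assigns each job to a random admissible machine. It stretches the fractional completion times and adds the random shift, which gives each job a tentative time $g_j$. Jobs with similar lengths and similar tentative times form a batch, and the batches are run one after another.\footnote{We describe the algorithm in exact real arithmetic. Polynomially many bits suffice, since an error of $1$ in $b_{ij}$ or of $1/4$ in $g_j$ affects only the constants below. For $g_j$, this is because every width is at least $1$ and \eqref{eq:gap} has slack.}

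\begin{algorithm}[htb]
\caption{Rounding by Random Shifts}
\label{alg:round}
\begin{algorithmic}[1]
\Require A feasible solution $(x,C,\rho,d)$ of Anchor-LP and a number $T\ge\max_jC_j$.
\Ensure A schedule of the jobs in $J$.
\State Sample the random shift $h$, using \eqref{eq:cov}.
\For{each job $j\in J$}
\State Independently, pick an admissible machine $\mu(j)=i$ with probability proportional to $x_{ij}$.
\State $g_j\gets2L\,C_j+h_j$.
\State Let the \emph{width} $\ell_j$ be the smallest number in $\{1,B,B^2,\dots\}$ that is at least $p_{\mu(j)j}$.
\State Let the \emph{stamp} be $\tau_j\gets\ell_j\lfloor g_j/\ell_j\rfloor$.
\EndFor
\State Partition $J$ into \emph{batches}, so that two jobs share a batch exactly when they have the same width and the same stamp.
\For{each batch, in nondecreasing order of stamps}
\State Every machine $i$ runs the jobs of the batch with $\mu(j)=i$ consecutively.
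\State Wait until all machines have finished.
\EndFor
\end{algorithmic}
\end{algorithm}

\subsection{Analysis}
\label{sec:analysis}

The main task is to bound the load of one machine in one batch. For the next three lemmas, fix a machine $i$ and a scale $\ell\in\cS$. Define
\[
J_{i,\ell}:=\{j\in J: i\text{ is admissible for }j\text{ and }p_{ij}\le\ell\}.
\]
For $j\in J_{i,\ell}$, let $v_j:=p_{ij}x_{ij}>0$ be the fractional load of $j$, and write $v(A):=\sum_{j\in A}v_j$. We first put the local budgets into a quadratic form.

\begin{lemma}
\label{lem:quadratic}
For every $A\subseteq J_{i,\ell}$ and every $z\in J$,
\[
v(A)^2\le\sum_{j\in A}\left(6\ell\,v_j+24\,p_{ij}d_{ijz}\right).
\]
\end{lemma}

\begin{proof}
This is clear if $v(A)\le6\ell$. Otherwise, let $R$ be the largest power of two that is at most $v(A)/6$. Then $R>v(A)/12$. Also $R\ge\ell\ge p_{ij}\ge1$ for all $j\in A$, since $\ell$ is a power of two. So \eqref{lp:budget} gives
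\[
v(A)-\frac1R\sum_{j\in A}p_{ij}d_{ijz}\le3R\le\frac{v(A)}2.
\]
Hence $\sum_{j\in A}p_{ij}d_{ijz}\ge R\,v(A)/2\ge v(A)^2/24$.
\end{proof}

We now apply this inequality at every node and sum over the levels. Let $D:=200\log n$. This parameter plays the role of the height of the tree in~\cite{LXZ24}.

\begin{lemma}
\label{lem:order}
There is a linear order $<$ on $J_{i,\ell}$ such that, for every $j\in J_{i,\ell}$,
\[
\sum_{k>j}v_k\,\kappa_\ell(j,k)\le D.
\]
\end{lemma}

\begin{proof}
Let $A\subseteq J_{i,\ell}$ be nonempty. Let $A_{\sigma,z,y}$ be the set of jobs of $A$ that are contained in the node $(\sigma,z,y)$. For each scale $\sigma$, Lemma~\ref{lem:quadratic} gives
\begin{align*}
\sum_{j,k\in A}v_jv_k\,o_\sigma(j,k)
&=\sum_{z\in J}\int_0^1v(A_{\sigma,z,y})^2\,dy\\
&\le\sum_{z\in J}\sum_{j\in A}\pi_j^\sigma(z)\left(6\ell\,v_j+24\,p_{ij}d_{ijz}\right)\\
&=\sum_{j\in A}v_j\left(6\ell+\frac{24}{x_{ij}}\sum_{z\in J}\pi_j^\sigma(z)\,d_{ijz}\right).
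\end{align*}
Divide by $\sigma$ and sum over the scales $\sigma\ge\ell$. We have $\sum_{\sigma\ge\ell}\ell/\sigma\le2$, and $b_{ij}\le8\log n$ by admissibility. Therefore
\[
\sum_{j\in A}v_j\sum_{k\in A}v_k\,\kappa_\ell(j,k)\le\sum_{j\in A}v_j\,(12+24\,b_{ij})\le D\cdot v(A).
\]
By averaging, some $j\in A$ satisfies $\sum_{k\in A}v_k\kappa_\ell(j,k)\le D$. Start with $A=J_{i,\ell}$, put such a job first, remove it from $A$, and repeat.
\end{proof}

Fix such an order. It depends only on the LP solution, $T$, $i$ and $\ell$, and it is unrelated to $\prec$. For $j\in J_{i,\ell}$, define
\[
Y_{i,\ell,j}:=\sum_{k>j}p_{ik}\cdot\mathbf{1}\big[\mu(k)=i\text{ and }|g_k-g_j|\le\ell\big].
\]
This is the load that later jobs place on machine $i$ near the tentative time of $j$. The following key lemma is our version of the moment bound in~\cite{LXZ24}.

\begin{lemma}
\label{lem:moment}
For every $j\in J_{i,\ell}$, we have $\E\left[\exp\left(\dfrac{Y_{i,\ell,j}}{384\,D\,\ell}\right)\right]\le e$.
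\end{lemma}

\begin{proof}
Let $\lambda:=1/(384D\ell)$, and let $X_k$ be the indicator of job $k$ in the definition of $Y_{i,\ell,j}$. Since $\lambda p_{ik}\le1$, and $e^t\le1+2t$ for $t\in[0,1]$,
\begin{equation}
\label{eq:expand}
\E\left[e^{\lambda Y_{i,\ell,j}}\right]\le\E\prod_{k>j}(1+2\lambda p_{ik}X_k)=\sum_{A\subseteq\{k:\,k>j\}}\Pr[X_k=1\ \forall k\in A]\prod_{k\in A}2\lambda p_{ik}.
\end{equation}

Fix a set $A$ in this sum. The machine choices are independent of each other and of $h$, and $\Pr[\mu(k)=i]\le2x_{ik}$ by Observation~\ref{obs:filter}. Reveal $h_j$, and then reveal $h_k$ for $k\in A$ in increasing order. Once $h_j$ is known, the condition $|g_k-g_j|\le\ell$ confines $h_k$ to a known interval of length $2\ell$. Applying Lemma~\ref{lem:shift}(ii) at each step, we obtain
\[
\Pr[X_k=1\ \forall k\in A]\le\prod_{k\in A}\Bigg(2x_{ik}\cdot32\,\ell\sum_{u\in A\cup\{j\}:\ u<k}\kappa_\ell(u,k)\Bigg).
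\]
For $u<k$, put
\[
a(u,k):=128\,\lambda\,\ell\,v_k\,\kappa_\ell(u,k)=\frac{v_k\,\kappa_\ell(u,k)}{3D}.
\]
By Lemma~\ref{lem:order}, we have $\sum_{k>u}a(u,k)\le1/3$ for every $u$. Substituting into \eqref{eq:expand} gives
\begin{equation}
\label{eq:trees}
\E\left[e^{\lambda Y_{i,\ell,j}}\right]\le\sum_{A\subseteq\{k:\,k>j\}}\ \prod_{k\in A}\ \sum_{u\in A\cup\{j\}:\ u<k}a(u,k).
\end{equation}

Call a rooted tree on a subset of $J_{i,\ell}$ \emph{increasing} if every child comes after its parent in the order. Its weight is the product of $a(u,k)$ over all pairs of a parent $u$ and a child $k$. A tree with one vertex has weight $1$. Let $\Phi_u$ be the total weight of the increasing trees with root $u$. Expanding the product in \eqref{eq:trees} chooses an earlier parent for each $k\in A$. Hence the right side of \eqref{eq:trees} equals $\Phi_j$.

We prove that $\Phi_u\le e$ by induction, from the last job to the first. A tree with root $u$ is determined by the set of children of $u$ and by the subtree of each child. Dropping the requirement that these subtrees be disjoint only adds nonnegative terms. So
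\[
\Phi_u\le\prod_{k>u}\big(1+a(u,k)\,\Phi_k\big)\le\exp\Big(e\sum_{k>u}a(u,k)\Big)\le e^{e/3}\le e.
\]
For the last job the product is empty, so this also covers the base case.
\end{proof}

\begin{lemma}
\label{lem:round}
There is an absolute constant $c\ge1$ such that, with probability at least $1-2/n^2$, Algorithm~\ref{alg:round} returns a feasible schedule of makespan at most $c\,\alpha\,T$.
\end{lemma}

\begin{proof}
Since $\mu(j)$ is admissible and $16B\le L$, every job satisfies
\begin{equation}
\label{eq:width}
\ell_j<B\,p_{\mu(j)j}\le4BP_j\le LP_j/4.
\end{equation}
In particular, $\ell_j$ is a power of two below $4BT$. So either $\ell_j<T/n$ or $\ell_j\in\cS$.

\paragraph{Two good events.}
The first event is that
\begin{equation}
\label{eq:lipschitz}
|h_j-h_k|\le L\,\rho(j,k)\qquad\text{for all }j,k\in J.
\end{equation}
By Lemma~\ref{lem:shift}(i) and the Gaussian tail bound, a given pair violates this with probability at most $2\exp(-L^2/(16H))\le2e^{-4\log n}\le2n^{-4}$. (If $\rho(j,k)=0$, then $h_j=h_k$ almost surely.) So \eqref{eq:lipschitz} fails with probability at most $n^{-2}$.

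Let $K:=1+1152\,D\log n=O(\log^2n)$. The second event is that
\begin{equation}
\label{eq:load}
Y_{\mu(j),\ell_j,j}\le(K-1)\,\ell_j\qquad\text{for all }j\in J\text{ with }\ell_j\in\cS.
\end{equation}
Fix $j$ and condition on $\mu(j)=i$. This determines $\ell:=\ell_j$. If $\ell\in\cS$, then $j\in J_{i,\ell}$, and $Y_{i,\ell,j}$ is independent of $\mu(j)$. By Lemma~\ref{lem:moment} and Markov's inequality, $j$ violates \eqref{eq:load} with probability at most $e\cdot e^{-3\log n}\le n^{-3}$. So \eqref{eq:load} fails with probability at most $n^{-2}$. From now on, assume that both events hold.

\paragraph{Feasibility.}
By construction, no machine runs two jobs at once. Let $j\prec k$. By \eqref{eq:lipschitz}, \eqref{lp:prec} and \eqref{eq:width},
\begin{equation}
\label{eq:gap}
g_k-g_j\ge2L(C_k-C_j)-L\rho(j,k)\ge L(C_k-C_j)\ge LP_k>4\ell_k.
\end{equation}
Hence $\tau_k>g_k-\ell_k>g_j\ge\tau_j$. So the batch of $j$ ends before the batch of $k$ begins.

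\paragraph{Makespan.}
The batches of width less than $T/n$ contain at most $n$ jobs, each shorter than $T/n$. Together they take time at most $T$.

Consider a batch of width $\ell\in\cS$, and a machine $i$ that runs some job of this batch. All jobs of the batch on $i$ belong to $J_{i,\ell}$. Let $j$ be the first of them in the order of Lemma~\ref{lem:order}. Every other one, say $k$, has the same stamp as $j$, so $|g_k-g_j|<\ell$. The load of $i$ in the batch is thus at most $p_{ij}+Y_{i,\ell,j}$. By \eqref{eq:load}, the batch takes time at most $K\ell$.

By \eqref{eq:lipschitz} and $\rho\le2T$, all tentative times lie in an interval of length $4LT$. So there are at most $4LT/\ell+2$ batches of width $\ell$. Since $\ell\le LT/4$ by \eqref{eq:width}, they take total time at most $K(4LT+2\ell)\le5KLT$.

It remains to count the widths that occur in $\cS$. They are powers of $B$ in $[T/n,4BT]$, and any two of them differ by a factor of at most $B\Delta$. Their number is therefore at most
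\[
2+\log_B\min\{4n,\Delta\}=O\left(1+\frac{\log\min\{n,\Delta\}}{\log\log n}\right).
\]
Since $KL=O(\log^3n)$, the makespan is $O(\alpha T)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:makespan}]
Minimize $T$ subject to Anchor-LP and $C_j\le T$ for all $j$. This takes polynomial time, and $T\le\opt$ by Observation~\ref{obs:relax}. Repeat Algorithm~\ref{alg:round} until its output is feasible and has makespan at most $c\,\alpha\,T$. Both conditions can be checked in polynomial time. By Lemma~\ref{lem:round}, each attempt succeeds with probability at least $7/8$.
\end{proof}

\begin{corollary}
\label{cor:umps}
If all finite processing times are equal, then $\Rprec$ has an $O(\log^3n)$-approximation in expected polynomial time. If unit-length UMPS is NP-hard to approximate within $n^\epsilon$ for some constant $\epsilon>0$, then $\mathrm{NP}=\mathrm{ZPP}$.
\end{corollary}

\begin{proof}
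The first claim is Theorem~\ref{thm:makespan} with $\Delta=1$. It covers unit-length UMPS, where $p_{ij}=1$ on the prescribed machine of $j$ and $p_{ij}=\infty$ elsewhere. The ratio is below $n^\epsilon$ once $n$ exceeds a constant, and smaller instances can be solved exactly. The algorithm never errs, so the assumed hardness gives $\mathrm{NP}\subseteq\mathrm{ZPP}$.
\end{proof}

\section{Weighted Completion Time}
\label{sec:completion}

We now give each job $j$ a weight $w_j\ge0$ and a release date $r_j\ge0$, before which it cannot start. The goal is to minimize the weighted sum of the completion times.

\begin{theorem}
\label{thm:completion}
Given a feasible solution $(x,C,\rho,d)$ of Anchor-LP, one can compute in expected polynomial time a feasible schedule that respects the release dates and completes every job $j$ by time $O(\alpha)\cdot C_j$. Consequently, $R\,|\,r_j,\mathrm{prec}\,|\sum_jw_jC_j$ and $R\,|\,r_j,\mathrm{prec}\,|\,C_{\max}$ have $O(\alpha)$-approximations.
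\end{theorem}

The proof groups the jobs geometrically by their fractional completion times, as in Hall, Schulz, Shmoys and Wein~\cite{HSSW97}. It uses the fact that Anchor-LP is closed under deleting jobs.

\begin{observation}
\label{obs:restrict}
Let $J'\subseteq J$. The variables whose job indices all lie in $J'$ form a feasible solution of Anchor-LP for the instance induced by $J'$, with zero release dates.
\end{observation}

\begin{proof}
Each constraint \eqref{lp:budget} loses only nonnegative terms, and \eqref{lp:release} becomes weaker. The remaining constraints for $J'$ are among those for $J$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:completion}]
For each integer $a\ge0$, let $G_a:=\{j:2^{a-1}<C_j\le2^a\}$. These groups partition $J$, because $C_j\ge1$. Apply Lemma~\ref{lem:round} to each nonempty group $G_a$, with $T=2^a$ and with the values of $n$ and $\Delta$ from the whole instance. This is possible by Observation~\ref{obs:restrict}. Repeating until success, we obtain a schedule of $G_a$ of length at most $c\alpha2^a$. Run it in the interval $[c\alpha2^a,c\alpha2^{a+1}]$.

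The intervals of different groups do not overlap. If $j\prec k$, then $C_j<C_k$ by \eqref{lp:prec}. So either $j$ is in an earlier group than $k$, or they are in the same group and its schedule orders them correctly. A job $j\in G_a$ has $r_j\le C_j\le2^a\le c\alpha2^a$, so its release date is respected. It completes by time $c\alpha2^{a+1}<4c\alpha\,C_j$.

For the last claim, first minimize $\sum_jw_jC_j$, or $\max_jC_j$, over Anchor-LP. By Observation~\ref{obs:relax}, the minimum is at most the optimum of the scheduling problem.
\end{proof}

\section{Conclusion}

We gave an $O(\log^4n/\log\log n)$-approximation for precedence-constrained scheduling on unrelated machines, for both makespan and weighted completion time. The ratio improves to $O(\log^3n)$ for unit-length jobs, which refutes the UMPS conjecture unless $\mathrm{NP}=\mathrm{ZPP}$. The proof shows that the local budgets and the moment method of~\cite{LXZ24} can be used without a recursive description of the feasible solutions.

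The correct power of $\log n$ remains open. Our ratio is the product of four factors: the stretch $L$, the height parameter $D$, the union bound, and the number of widths. The hardness inherited from job shops accounts for about one logarithm. A second question is whether the rounding can be derandomized. Finally, UMPS reduces to scheduling with non-uniform communication delays~\cite{DKRSTZ22}, but our algorithm does not handle such delays. It would be interesting to know whether that problem also has a polylogarithmic approximation.

\end{document}
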